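\documentclass[10pt]{article}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\def\eps{\varepsilon}
\def\qed{\hfill $\square$ \bigskip}
\def\P{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\RR{\mathbb{R}}
\def\Poly{\mathcal{P}}
\def\Vol{\mathrm{Vol}}
\def\KL{\mathrm{KL}}
\def\tr{\mathrm{tr}}

\title{\textsf{The Volume of a Convex Body can be Computed from Random Points in Subexponential Time}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give an algorithm which receives independent uniform points from an arbitrary convex body in $\RR^n$, has no other access to the body, and approximates its volume within a factor $1\pm\eps$ in time $\exp(O(n^{5/7}\log^5(n/\eps)))$.
\end{abstract}

\section{Introduction}

The cost of computing the volume of a convex body $K\subset\RR^n$ depends on how the body is presented. With a \textbf{membership oracle}, polynomial time suffices, by the theorem of Dyer, Frieze and Kannan \cite{DFK}. Lov\'asz asked whether there is also a fast algorithm for the \textbf{random point oracle}, which only supplies independent points distributed uniformly in $K$. Eldan \cite{E1} ruled out polynomial time: for some small constant $c>0$, even $e^{n^c}$ random points do not determine the volume. This leaves open whether the problem requires exponential time. \\

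There are reasons to expect that it does. The standard estimators are based on the convex hull of the sample (see \cite{BR}), and the hull of $N$ points in a ball fills at most a fraction $N2^{-n}$ of it \cite{El}. Nor can one first learn the body and then measure it, since learning a convex body to a fixed small accuracy takes exponentially many points \cite{KDR}. We know of no earlier algorithm for general convex bodies with running time $e^{o(n)}$. This note gives one. \\

By \textbf{running time} we mean the total number of oracle calls, draws of uniform or Gaussian random numbers, and elementary operations on real numbers (arithmetic, comparisons, square roots and exponentials). Nothing about the position, the size or the boundary of $K$ is given in advance. We prove the following theorem.

\begin{thm}\label{main}
There is a randomized algorithm with the following property. Given $n\ge2$, $0<\eps<1/2$ and the random point oracle of a convex body $K\subset\RR^n$, it runs in time
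$$
\exp\left(Cn^{5/7}\log^5(n/\eps)\right)
$$
and outputs a number which, with probability at least $0.9$, lies between $(1-\eps)\Vol(K)$ and $(1+\eps)\Vol(K)$. Here $C$ is a universal constant.
\end{thm}

We stress that this is a bound on the entire computation, and not only on the number of points. Combined with \cite{E1}, it places the running time of the best algorithm for a constant-factor approximation between $\exp(n^{c})$ and $\exp(n^{5/7+o(1)})$. We do not claim that the exponent $5/7$ is optimal. \\

Eldan also asked about the \textbf{volume radius} $\Vol(K)^{1/n}$. By the solution of the slicing problem \cite{KL}, the covariance matrix determines it up to a universal factor. Our method gives a factor arbitrarily close to one, in less time than Theorem \ref{main} requires.

\begin{thm}\label{radius}
For $1/n\le\eta\le1$, the volume radius of a convex body in $\RR^n$ can be approximated within a factor $1+\eta$ from its random point oracle, with probability at least $0.9$, in time $\exp(Cn^{1/3}\eta^{-4/3}\log^7n)$.
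\end{thm}

For comparison, Klivans, O'Donnell and Servedio \cite{KOS} learn convex sets in time $2^{\tilde O(\sqrt n)}$ from labelled Gaussian samples. There the reference measure is known and comes with an orthogonal basis. In our setting neither is available. The problem of learning a body from its uniform points goes back to \cite{FJK}, and a lower bound $2^{\Omega(\sqrt n)}$ for it was proved in \cite{GR}. \\

The plan of the proof is as follows. If $q$ is a probability density concentrated on a dilate $K_+=(1+\lambda)K$, then the average of $q$ over uniform points of $K_+$ is about $1/\Vol(K_+)$. So we look for such a density which is not too peaked and which we can evaluate. Put $K$ in nearly isotropic position, let $\nu$ be the probability density proportional to $e^{-\tau|x|^2/2}\mathbf 1_K$, and let $q$ be the convolution of $\nu$ with a Gaussian of variance $\sigma^2$. Ignoring logarithmic factors, we will show that: \\
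1. The density $q$ is concentrated on $(1+\sigma)K$. The dilation costs a factor $e^{\sigma n}$ in the variance of the average. \\
2. Passing from the uniform measure to $\nu$ costs a factor $e^{\tau^2n}$. \\
3. The density $q$ is the endpoint law of a diffusion whose drift is accurately approximated by polynomials of degree $1/(\tau\sigma^2)$. These polynomials are found by least squares, and they allow us to evaluate $q$ well enough. \\
The three exponents balance at $\tau=n^{-1/7}$ and $\sigma=n^{-2/7}$. \\

Several ingredients come from earlier work. The diffusion is Eldan's stochastic localization \cite{E2}. Running it with an approximate drift, and bounding the error in relative entropy, is the method of \cite{EMS} and \cite{CCL}. Polynomial regression for the drift was used for Gaussian mixtures in \cite{GKL}, and the evaluation of a likelihood by weights on paths appears in \cite{SD}. Lemma \ref{decay} keeps track of the curvature term in a computation of Klartag and Putterman \cite{KP}. Related approximation results for uniformly log-concave measures have been announced by Bizeul and Klartag (see \cite[Appendix A]{LMV}). Lemma \ref{tilt} is close in spirit to the thin-shell stability studied by Kook and Vempala \cite{KV}. We prove the versions that we need. \\

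Section 2 establishes a dimension-free estimate for polynomial approximation. Section 3 deals with items 1 and 2, and Section 4 with item 3. The algorithms are assembled in Section 5. \\

We end the introduction with notation and with the results that we quote. Universal constants are denoted by $C,c,C_1,\dots$. We write $D_n$ for the Euclidean unit ball, $\gamma_s$ for the density of $N(0,sI)$, and $G$ for a standard Gaussian vector independent of everything else. The symbol $|\cdot|$ is the Euclidean norm of a vector or the Hilbert--Schmidt norm of a tensor, $\Poly_k$ is the space of polynomials of degree at most $k$, and $\KL$ is relative entropy. Isotropic means centered with identity covariance. We set
$$
\ell=\log(n/\eps),\qquad \delta=\eps/1000,
$$
and call a quantity \emph{polynomial} if it is at most $(n/\eps)^C$. A density $\rho$ is \emph{$\kappa$-uniformly log-concave} if $\rho\, e^{\kappa|x|^2/2}$ is log-concave. It has \emph{Poincar\'e constant} at most $b$ if $\mathrm{Var}_\rho f\le b\int|\nabla f|^2\rho$ for all smooth $f$. \\

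\noindent\textbf{(A)} A $\kappa$-uniformly log-concave density has Poincar\'e constant at most $1/\kappa$, and its convolution with $\gamma_s$ is $(s+1/\kappa)^{-1}$-uniformly log-concave \cite{BL}. \\
\textbf{(B)} A log-concave measure in dimension at most $n$, with covariance at most $I$, has Poincar\'e constant at most $C\log n$ \cite{K}. (The logarithm has since been removed \cite{BKL}, but we do not need this.) \\
\textbf{(C)} If $X$ is isotropic and log-concave in $\RR^n$, and $F:\RR^n\to[0,\infty)$ is convex and positively $1$-homogeneous, then $\EE F(G)\le C\log n\cdot\EE F(X)$ \cite[Theorem 1.5 and Corollary 1.6]{BK}. \\
\textbf{(D)} An isotropic convex body contains $D_n$ and is contained in $(n+1)D_n$ \cite{KLS}. \\
\textbf{(E)} Let $(U,W)$ be a random pair with $W\in[-A,A]$, let $f(U)=\EE[W|U]$, and let $\mathcal F$ be a linear space of functions of dimension at most $d$. Let $\hat f$ be the least squares fit from $\mathcal F$ to $N$ independent copies of $(U,W)$, truncated to $[-A,A]$. Then \cite[Theorem 11.3]{GKKW}
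$$
\EE(\hat f(U)-f(U))^2\le CA^2\,\frac{d(1+\log N)}{N}+8\inf_{p\in\mathcal F}\EE(p(U)-f(U))^2 .
$$

\section{Polynomials and Gaussian Noise}

Our goal in this section is to approximate a smooth function by polynomials under a uniformly log-concave measure. The degree may depend on the dimension only logarithmically. The first step shows that noise almost erases a function which is orthogonal to the polynomials of low degree.

\begin{lem}\label{decay}
Let $Y$ have a compactly supported, $\kappa$-uniformly log-concave density $\rho$. Let $g$ be bounded and orthogonal to $\Poly_k$ in $L_2(\rho)$. Then for every $s>0$,
$$
\EE\left(\EE\left[g(Y)\,\big|\,Y+\sqrt sG\right]\right)^2\le(1+\kappa s)^{-(k+1)}\,\EE g(Y)^2 .
$$
\end{lem}
\textbf{Proof:}
We may assume $g\ne0$ in $L_2(\rho)$. Define
$$
p_s=\rho*\gamma_s=e^{-V_s},\qquad g_s=\frac{(g\rho)*\gamma_s}{p_s},\qquad F(s)=\int g_s^2p_s,\qquad J(s)=\int|\nabla g_s|^2p_s .
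$$
Then $F(s)>0$ is the quantity to be bounded. Since $g$ is bounded and $\rho$ has compact support, the derivatives of $g_s$ and $V_s$ grow at most polynomially while $p_s$ has Gaussian decay, locally uniformly in $s$. This justifies the differentiations and integrations by parts below.

Put $\mathcal A=\frac12\Delta-\langle\nabla V_s,\nabla\rangle$. Both $p_s$ and $g_sp_s$ solve the heat equation. Hence $\partial_sg_s=\mathcal Ag_s$, and for a family $\phi_s$ of functions with the same growth properties,
$$
\frac d{ds}\int\phi_sp_s=\int\left(\partial_s\phi_s+\tfrac12\Delta\phi_s\right)p_s=\int(\partial_s\phi_s-\mathcal A\phi_s)\,p_s .
$$
Taking $\phi_s=g_s^2$ and then $\phi_s=|\nabla g_s|^2$ gives
$$
F'=-J,\qquad J'=-\int\left(|\nabla^2g_s|^2+2\langle\nabla^2V_s\nabla g_s,\nabla g_s\rangle\right)p_s .
$$
Let $L=\Delta-\langle\nabla V_s,\nabla\rangle$. Bochner's formula and the Cauchy--Schwarz inequality, applied to $J=-\int g_s(Lg_s)p_s$, yield
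$$
\int\left(|\nabla^2g_s|^2+\langle\nabla^2V_s\nabla g_s,\nabla g_s\rangle\right)p_s=\int(Lg_s)^2p_s\ge\frac{J^2}F .
$$
The remaining copy of the curvature term is at least $J/(s+1/\kappa)$, by (A). Therefore
$$
\left(\frac JF\right)'=\frac{J'}F+\frac{J^2}{F^2}\le-\frac1{s+1/\kappa}\cdot\frac JF .
$$
So $(s+1/\kappa)J/F$ is non-increasing. Equivalently, $\log F$ is a convex function of $v=\log(1+\kappa s)$.

We now use the orthogonality, at $s=\infty$. With $\xi=s^{-1/2}$, a change of variables gives $F(s)=\EE[N_g(G)^2/N_1(G)]$, where
$$
N_g(z)=\int g(x)\,e^{\xi\langle z,x\rangle-\xi^2|x|^2/2}\rho(x)\,dx .
$$
The coefficient of $\xi^j$ in the exponential is a polynomial of degree $j$ in $x$. By Taylor's theorem, for $\xi\le1$ we have $|N_g(z)|\le\xi^{k+1}e^{M(1+|z|)}$ and $N_1(z)\ge e^{-M(1+|z|)}$, with $M$ independent of $\xi$ and $z$. Thus $F(s)=O(s^{-(k+1)})$ as $s\to\infty$.

It follows that $\log F+(k+1)v$ is convex in $v$ and bounded above as $v\to\infty$, so it is non-increasing. Since $F(s)\le\EE g(Y)^2$ for all $s$, letting $s\to0$ finishes the proof.
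\qed

We will twice use the following iteration of the Poincar\'e inequality. If $\rho$ has Poincar\'e constant at most $b$, and $\int(\nabla^jf)\rho=0$ for all $0\le j<r$, then
\begin{equation}\label{iterated}
\int f^2\rho\le b^r\int|\nabla^rf|^2\rho .
\end{equation}
The main lemma of this section combines the two estimates. Given a slightly noisy copy of $Y$, inequality (\ref{iterated}) approximates $f(Y)$ by a polynomial of small degree whose coefficients depend on the noisy copy. Lemma \ref{decay} then removes this dependence.

\begin{lem}\label{approx}
Let $\rho$ be a $\kappa$-uniformly log-concave density supported in $RD_n$, where $R\ge1$. Let $f$ be smooth, let $r\ge1$, and suppose that $|\nabla^jf|\le B$ on $RD_n$ for $0\le j<r$. Then for all $k\ge0$ and $u>0$,
$$
\min_{p\in\Poly_{k+r}}\|f-p\|_{L_2(\rho)}\le u^{r/2}\sup_{RD_n}|\nabla^rf|+2B(3nR)^r(1+\kappa u)^{-k/2}.
$$
\end{lem}
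\textbf{Proof:}
Let $g$ be $f$ minus its orthogonal projection onto $\Poly_{k+r}$. It is bounded on $RD_n$. Let $Y$ have density $\rho$ and put $Y'=Y+\sqrt uG$. For each value $y'$, let
$$
p_{y'}(y)=\sum_{|\alpha|<r}c_\alpha(y')\frac{y^\alpha}{\alpha!}
$$
be the polynomial for which $\EE[\nabla^j(f-p_{y'})(Y)\,|\,Y'=y']=0$ for all $j<r$. Here $\alpha$ is a multi-index of order $|\alpha|$. These conditions form the triangular system
$$
c_\alpha+\sum_{\beta\ne0}c_{\alpha+\beta}\,\frac{\EE[Y^\beta|Y'=y']}{\beta!}=\EE[\partial^\alpha f(Y)|Y'=y'].
$$
Let $m_j$ be the supremum of $|c_\alpha(y')|$ over $|\alpha|=j$ and all $y'$, with $m_j=0$ for $j\ge r$. Since $\sum_{|\beta|=i}1/\beta!=n^i/i!$, we get $m_j\le B+\sum_{i\ge1}m_{j+i}(nR)^i/i!$. Downward induction, using $\frac13+(e^{1/3}-1)<1$, gives
\begin{equation}\label{coeff}
m_j\le B(3nR)^{r-j}.
\end{equation}

Now split
$$
\|g\|_2^2=\EE f(Y)g(Y)=\EE\left[(f-p_{Y'})(Y)\,g(Y)\right]+\EE\left[p_{Y'}(Y)\,g(Y)\right].
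$$
The conditional law of $Y$ given $Y'$ is $(1/u)$-uniformly log-concave. By (A) and (\ref{iterated}), the first term is at most $u^{r/2}\sup|\nabla^rf|\cdot\|g\|_2$. The second term equals
$$
\sum_{|\alpha|<r}\frac1{\alpha!}\,\EE\Big[c_\alpha(Y')\,\EE[Y^\alpha g(Y)\,|\,Y']\Big].
$$
Each function $y^\alpha g$ is orthogonal to $\Poly_k$ and has norm at most $R^{|\alpha|}\|g\|_2$. By Lemma \ref{decay} and (\ref{coeff}), the sum is at most
$$
(1+\kappa u)^{-k/2}\|g\|_2\sum_{j<r}B(3nR)^{r-j}\frac{(nR)^j}{j!}\le2B(3nR)^r(1+\kappa u)^{-k/2}\|g\|_2 .
$$
Dividing by $\|g\|_2$, if it is not zero, proves the lemma.
\qed

\section{Preparing the Body}

Let $\mu$ be the uniform probability measure on $K$ and let $X\sim\mu$. The algorithm starts by drawing $Cn^4$ points and applying the affine map which makes their empirical distribution isotropic. The determinant of this map is known, so it suffices to estimate the volume of the image. In the isotropic position of $K$ we have $|X|\le n+1$ by (D). Chebyshev's inequality, applied to the empirical first and second moments in that position, shows that with probability at least $0.99$ the image satisfies
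\begin{equation}\label{position}
|\EE X|\le\tfrac1{10},\qquad\tfrac12I\preceq\mathrm{Cov}(X)\preceq\tfrac32I .
\end{equation}
We assume (\ref{position}) from now on. Together with (D), it implies
\begin{equation}\label{round}
\tfrac12D_n\subset K\subset2nD_n,\qquad\EE XX^T\preceq2I .
\end{equation}

Fix parameters $\tau,\sigma\in[1/n,1]$. Define the probability densities
$$
\nu(x)\propto e^{-\tau|x|^2/2}\mathbf 1_K(x),\qquad q=\nu*\gamma_{\sigma^2}.
$$
Then $\nu$ is $\tau$-uniformly log-concave. We first check that $q$ stays close to $K$.

\begin{lem}\label{inside}
Let $\lambda=C_1\sigma\ell$, with $C_1$ a large enough constant, and let $K_+=(1+\lambda)K$. Then $\int_{K_+}q\ge1-\delta$.
\end{lem}
\textbf{Proof:}
Let $\|\cdot\|_K$ be the gauge of $K$, which is $2$-Lipschitz by (\ref{round}). Put $\Sigma=\mathrm{Cov}(X)$. Since $\Sigma\succeq I/2$, Jensen's inequality and (C) give
$$
\EE\|G/\sqrt2\|_K\le\EE\|\Sigma^{1/2}G\|_K\le C\log n\cdot\EE\|X-\EE X\|_K\le2C\log n .
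$$
By Gaussian concentration, $\|G\|_K\le C_1\ell$ with probability at least $1-\delta$. On this event $K+\sigma G\subset K+\lambda K=K_+$.
\qed

Next we bound the price of the Gaussian factor. The trivial bound is $e^{\tau n}$. The following lemma replaces $\tau$ by $\tau^2$, up to a logarithm.

\begin{lem}\label{tilt}
For every $t\ge0$,
$$
\log\EE\exp\left(-\tfrac t2\left(|X|^2-\EE|X|^2\right)\right)\le Ct^2n\log n .
$$
\end{lem}
\textbf{Proof:}
Let $\pi$ be the probability measure proportional to $e^{-t|x|^2/2}\mu$. Let $M_0$ and $M$ be the second moment matrices of $\mu$ and $\pi$. The left-hand side equals
$$
S=\tfrac t2\,\tr(M_0-M)-\KL(\pi\|\mu).
$$
Let $E$ be spanned by the eigenvectors of $M_0-M$ with positive eigenvalues. If $E=\{0\}$ then $S\le0$. Otherwise, use a prime to denote marginals on $E$ and their second moment matrices. For a symmetric operator $Q$ on $E$ define
$$
\Gamma(Q)=\log\int e^{-\langle Qx,x\rangle/2}d\mu'+\tfrac12\tr(QM_0').
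$$
Relative entropy decreases under projection, and $M_0'-M'\succeq0$. So for every $Q\succeq tI$, the Gibbs variational principle gives
$$
S\le\tfrac12\tr\left(Q(M_0'-M')\right)-\KL(\pi'\|\mu')\le\Gamma(Q).
$$
It therefore suffices to show that $\varphi(s)=\inf_{Q\succeq sI}\Gamma(Q)$ is at most $Cs^2n\log n$ for all $s\ge0$.

The function $\Gamma$ is smooth and convex. Its gradient is $\frac12(M_0'-M_Q)$, where $M_Q$ is the second moment matrix of the probability measure $\mu_Q\propto e^{-\langle Qx,x\rangle/2}\mu'$. In particular $\Gamma$ and its gradient vanish at $0$. Hence $\varphi$ is convex and $0\le\varphi(s)\le\Gamma(sI)=O(s^2)$ as $s\to0$, so $\varphi$ is continuous on $[0,\infty)$. Restricting the integral to a small ball around the origin shows that $\Gamma(Q)\to\infty$ as $Q\to\infty$ in the positive cone. The infimum is thus attained, say at $Q_s$.

At $Q_s$, the derivative of $\Gamma$ in each positive semidefinite direction is non-negative. This means that $M_{Q_s}\preceq M_0'\preceq2I$. As $\mu_{Q_s}$ is log-concave, (B) yields
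$$
\frac{d^2}{dz^2}\Big|_{z=0}\Gamma(Q_s+zI)=\mathrm{Var}_{\mu_{Q_s}}\left(|x|^2/2\right)\le C\log n\cdot\tr M_{Q_s}\le A,
$$
where $A=2Cn\log n$. For $s>0$ and small $z$ of either sign we have $\varphi(s+z)\le\Gamma(Q_s+zI)$, with equality at $z=0$. So the upper symmetric second derivative of $\varphi$ is everywhere at most $A$, and $\varphi(s)-As^2/2$ is concave. This function vanishes at $0$ together with its right derivative. Hence it is non-positive.
\qed

Let $v=d\nu/d\mu$ and $H=\exp(C_2\tau^2n\log n)$, with $C_2$ large enough. Apply Lemma \ref{tilt} with $t=2\tau$ in the numerator below, and Jensen's inequality in the denominator. Since convolution with a probability density does not increase the $L_2$ norm, we obtain
\begin{equation}\label{flat}
\int v^2d\mu=\frac{\EE e^{-\tau|X|^2}}{(\EE e^{-\tau|X|^2/2})^2}\le H,\qquad\int q^2\le\int\nu^2\le\frac H{\Vol(K)} .
\end{equation}

This also lets us sample from $\nu$. Draw $M$ points from the oracle, and select one of them with probability proportional to $e^{-\tau|x|^2/2}$. By Jensen's inequality, the density of the selected point with respect to $\mu$ is
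$$
\EE\frac{Mv(x)}{v(x)+v(X_2)+\dots+v(X_M)}\ge\frac{Mv(x)}{v(x)+M}\ge v(x)-\frac{v(x)^2}M .
$$
Its law is therefore within $H/M$ of $\nu$ in total variation. Taking $M=\lceil100NH\rceil$, we conclude:
\begin{equation}\label{sample}
\begin{array}{l}
\mbox{with $O(N^2H)$ oracle calls we can produce $N$ points whose joint law}\\
\mbox{is within $0.01$ of $\nu^{\otimes N}$ in total variation.}
\end{array}
\end{equation}

\section{Learning the Drift}

In this section we construct an explicit Markov chain whose endpoint has approximately the density $q$. Let $Z\sim\nu$, let $(W_t)$ be an independent standard Brownian motion, and put
$$
\theta_t=tZ+W_t,\qquad0\le t\le T:=\sigma^{-2}.
$$
Then $\theta_T/T$ has density $q$. By Bayes' formula, the conditional law of $Z$ given $(\theta_s)_{s\le t}$ is $\nu_{t,\theta_t}$, where $\nu_{t,\theta}$ is the probability density proportional to
$$
e^{\langle\theta,x\rangle-t|x|^2/2}\nu(x).
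$$
This density is $(t+\tau)$-uniformly log-concave. Denote its barycenter by $a_t(\theta)$. We begin with a standard consequence of the Poincar\'e inequality.

\begin{lem}\label{smooth}
If $f$ is a coordinate of $a_t$, then $|\nabla^jf(\theta)|\le2n\,j!\,(t+\tau)^{-j/2}$ for all $j\ge0$ and $\theta\in\RR^n$.
\end{lem}
\textbf{Proof:}
Fix $\theta$ and write $\rho=\nu_{t,\theta}$. With
$$
e(\xi,x)=e^{\langle\xi,x\rangle}\Big/\int e^{\langle\xi,z\rangle}\rho(z)\,dz,
$$
we have $f(\theta+\xi)=\int x_i\,e(\xi,x)\rho(x)\,dx$ for some $i$. For a symmetric tensor $S$ of order $j$, let $p(x)=\langle S,\nabla_\xi^je(0,x)\rangle$. This is a polynomial with leading part $\langle S,x^{\otimes j}\rangle$, so $\nabla^jp=j!\,S$. Differentiating the identity $\int\nabla_x^be(\xi,x)\rho(x)\,dx=\xi^{\otimes b}$ exactly $j$ times at $\xi=0$ shows that $\int(\nabla^bp)\rho=0$ for $b<j$. By (A) and (\ref{iterated}), $\|p\|_{L_2(\rho)}\le j!\,(t+\tau)^{-j/2}|S|$. Finally, $\langle S,\nabla^jf(\theta)\rangle=\int x_i\,p\,\rho$, and $|x_i|\le2n$ on $K$.
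\qed

\begin{lem}\label{lowdeg}
Let $0<\zeta<1$, with $1/\zeta$ polynomial. There are a polynomial radius $R$ and a degree $k_0\le C\ell^4/(\tau\sigma^2)$, depending only on the parameters, such that the following holds. For every $t\in[0,T]$ and every coordinate $f$ of $a_t$, some $p\in\Poly_{k_0}$ satisfies
$$
\EE\left(f(\theta_t)-p(\theta_t)\mathbf 1_{\{|\theta_t|\le R\}}\right)^2\le\zeta .
$$
The constant $C$ depends only on the exponent in the bound on $1/\zeta$.
\end{lem}
\textbf{Proof:}
For $t=0$ a constant polynomial works, so let $t>0$. We have $|f|\le2n$ and $\EE|\theta_t|^2\le4n^2T^2+nT$. Hence, for a suitable polynomial $R\geq1$, the event $|\theta_t|>R$ contributes at most $\zeta/2$.

Let $\rho$ be the density of $\theta_t$ conditioned on $RD_n$. The vector $tZ$ is $(\tau/t^2)$-uniformly log-concave. By (A), $\rho$ is $\kappa$-uniformly log-concave with
$$
\kappa=\frac\tau{t(t+\tau)} .
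$$
We apply Lemma \ref{approx} with $u=(t+\tau)/(er)^2$. By Lemma \ref{smooth} and $\tau\ge1/n$, we may take $B=2n\,r!\,n^{r/2}$, and
$$
u^{r/2}\sup|\nabla^rf|\le\frac{2n\,r!}{(er)^r}\le2ne^{-r}.
$$
Moreover $\kappa u\ge\tau/(e^2r^2T)$, and this lower bound is less than $1$. Therefore
$$
\min_{p\in\Poly_{k+r}}\|f-p\|_{L_2(\rho)}\le2ne^{-r}+2B(3nR)^r\exp\left(-\frac{k\tau}{4e^2r^2T}\right).
$$
Take $r=\lceil C_3\ell\rceil$, so that the first term is at most $\sqrt\zeta/4$. Then $\log(2B(3nR)^r)=O(\ell^2)$. The second term is consequently at most $\sqrt\zeta/4$ for $k=\lceil C_4\ell^4T/\tau\rceil$. Set $k_0=k+r$.
\qed

We now discretize time. Let $m$ be a polynomial integer, large enough that the step $h=T/m$ satisfies
\begin{equation}\label{step}
256\,Thn^4\le\delta^2/200 .
\end{equation}
Put $t_i=ih$, and let $P$ be the law of $(\theta_{t_1},\dots,\theta_{t_m})$. Given bounded maps $\hat a_0,\dots,\hat a_{m-1}:\RR^n\to\RR^n$, let $\hat P$ be the law of $\omega=(\omega_1,\dots,\omega_m)$, where
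\begin{equation}\label{chain}
\omega_0=0,\qquad\omega_{i+1}=\omega_i+h\,\hat a_i(\omega_i)+\sqrt h\,G_i ,
\end{equation}
and the $G_i$ are independent standard Gaussian vectors.

\begin{lem}\label{learn}
In time
\begin{equation}\label{time}
\exp\left(\frac{C\ell^5}{\tau\sigma^2}+C\tau^2n\log n\right)
\end{equation}
one can compute, from the random point oracle, maps $\hat a_0,\dots,\hat a_{m-1}$ such that $d_{TV}(P,\hat P)\le\delta$ with probability at least $0.98$. Each map can be evaluated within the time bound (\ref{time}).
\end{lem}
\textbf{Proof:}
Apply Lemma \ref{lowdeg} with $\zeta=\delta^2/(900\,nT)$. Let $\mathcal F=\{p\,\mathbf 1_{RD_n}:p\in\Poly_{k_0}\}$. Its dimension is at most
$$
d=(n+1)^{k_0}\le\exp\left(C\ell^5/(\tau\sigma^2)\right).
$$
Suppose first that we have $N$ independent samples of $Z\sim\nu$. By adding Gaussian noise we obtain, for each $i$, $N$ independent copies of $(\theta_{t_i},Z)$. Define each coordinate of $\hat a_i$ as the least squares fit from $\mathcal F$ to the corresponding coordinate of $Z$, truncated to $[-2n,2n]$. Take $N$ equal to $d^2$ times a suitable polynomial factor, so that the first term in (E) is at most $\zeta$. Since $\EE[Z|\theta_t]=a_t(\theta_t)$, summing (E) over the coordinates gives
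\begin{equation}\label{risk}
\EE|\hat a_i(\theta_{t_i})-a_{t_i}(\theta_{t_i})|^2\le9n\zeta=\frac{\delta^2}{100\,T}.
\end{equation}
The expectation is over the training data and an independent $\theta_{t_i}$.

We compare $P$ and $\hat P$ one step at a time. Condition on the path up to time $t_i$, and abbreviate $a=a_{t_i}(\theta_{t_i})$ and $\hat a=\hat a_i(\theta_{t_i})$. Under $P$, the next increment divided by $\sqrt h$ has the law $\pi$ of $\sqrt hZ+G$, where $Z\sim\nu_{t_i,\theta_{t_i}}$. Under $\hat P$ it has the law $N(\sqrt h\,\hat a,I)$. The mean of $\pi$ is $\sqrt h\,a$, so
$$
\KL\left(\pi\,\|\,N(\sqrt h\,\hat a,I)\right)=\tfrac h2|a-\hat a|^2+\KL\left(\pi\,\|\,N(\sqrt h\,a,I)\right).
$$
The last term is at most the $\chi^2$-divergence between the same measures. With $Z'$ a conditionally independent copy of $Z$, this divergence equals
$$
\EE\exp\left(h\langle Z-a,Z'-a\rangle\right)-1\le256\,h^2n^4 .
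$$
Here we used that the exponent has mean zero and absolute value at most $16hn^2\le1$, and that $e^z\le1+z+z^2$ for $|z|\le1$.

By the chain rule, (\ref{step}) and (\ref{risk}), we get $\EE\,\KL(P\|\hat P)\le\delta^2/100$. Markov's and Pinsker's inequalities then give $d_{TV}(P,\hat P)\le\delta$ with probability at least $0.99$. Replacing the exact samples of $\nu$ by those of (\ref{sample}) adds at most $0.01$ to the failure probability. Each fit amounts to solving a linear system of size at most $d$, so the total time is bounded by a fixed power of $NHm n$.
\qed

\section{Reading off the Volume}

From now on, fix maps $\hat a_i$ for which $d_{TV}(P,\hat P)\le\delta$. We describe a path $\omega$ by its rescaled endpoint and its bridge,
$$
y=\omega_m/T,\qquad\beta_i=\omega_i-t_iy\quad(1\le i<m).
$$
Let $\mathcal B$ be the law of the Brownian bridge $(W_{t_i}-\frac{t_i}TW_T)_{1\le i<m}$. Let $\mathcal M$ be the measure on paths given by the product of Lebesgue measure in $y$ and $\mathcal B$ in $\beta$.

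The bridge of $\theta$ coincides with the bridge of $W$, which is independent of $(Z,W_T)$. Hence $P$ has density $q(y)$ with respect to $\mathcal M$. In the same way, the chain (\ref{chain}) without drift has density $\gamma_{\sigma^2}(y)$. It follows that the density of $\hat P$ with respect to $\mathcal M$ is
$$
w(\omega)=\gamma_{\sigma^2}(y)\exp\left(\sum_{i=0}^{m-1}\left(\langle\hat a_i(\omega_i),\omega_{i+1}-\omega_i\rangle-\tfrac h2|\hat a_i(\omega_i)|^2\right)\right).
$$
The algorithm can evaluate $w$, and $w$ will serve as our substitute for $q$. On the set where $w>2q$ we have $w\le2(w-q)$. This and Lemma \ref{inside} give
\begin{equation}\label{two}
\hat P(w>2q)\le2\delta,\qquad\hat P(y\notin K_+)\le2\delta .
\end{equation}

\noindent\textbf{Proof of Theorem \ref{main}}: \\
Draw a fresh point $X$ from the oracle and set $y=(1+\lambda)X$. Draw $\beta\sim\mathcal B$, and evaluate $w$ on the resulting path. Repeat this independently
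$$
N_1=\left\lceil400\,H(1+\lambda)^n/\delta^2\right\rceil
$$
times, and let $\bar w$ be the average. The algorithm outputs
$$
\frac1{(1+\lambda)^n\,\bar w}.
$$

Put $V=\Vol(K_+)=(1+\lambda)^n\Vol(K)$. The law of each path is the restriction of $\mathcal M$ to $\{y\in K_+\}$, divided by $V$. Write $w=w_1+w_2$, where $w_1=w\,\mathbf 1_{\{w\le2q\}}$. By (\ref{two}),
$$
V\,\EE w_1=\hat P(y\in K_+,\ w\le2q)\in[1-4\delta,1],\qquad V\,\EE w_2\le2\delta .
$$
By (\ref{flat}),
$$
V^2\,\EE w_1^2\le4V\int q^2\le4H(1+\lambda)^n .
$$
Chebyshev's inequality shows that, with probability at least $0.99$, the empirical average of $Vw_1$ is within $\delta$ of its expectation. Markov's inequality shows that, with probability at least $0.99$, the empirical average of $Vw_2$ is at most $200\delta$. On these two events,
$$
1-5\delta\le V\bar w\le1+201\delta .
$$
The output equals $\Vol(K)/(V\bar w)$ and $\delta=\eps/1000$, so it is correct up to a factor $1\pm\eps$. Including the failure of (\ref{position}) and of Lemma \ref{learn}, the total failure probability is at most $0.05$.

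Since $\lambda=C_1\sigma\ell$, the logarithm of the running time is at most
$$
C\left(\frac{\ell^5}{\tau\sigma^2}+\tau^2n\ell+\sigma n\ell\right).
$$
For $\tau=n^{-1/7}$ and $\sigma=n^{-2/7}$ this is $O(n^{5/7}\ell^5)$.
\qed

\noindent\textbf{Proof of Theorem \ref{radius}}: \\
Take $\eps=1/4$, so that $\ell\le C\log n$, and let $\sigma=c\eta/\log n$ for a small constant $c$. If $\sigma<n^{-2/7}$, then Theorem \ref{main} already achieves the required accuracy within the required time. Otherwise put $\tau=(n\sigma^2)^{-1/3}$. Then $\tau\in[1/n,1]$ and $\tau^2\le\sigma$.

Run the algorithm of Lemma \ref{learn}, generate one path of the chain (\ref{chain}), and output $w^{-1/n}$. By (\ref{flat}) and Markov's inequality, $q(y)\le100H/\Vol(K)$ with $P$-probability at least $0.99$, and hence with $\hat P$-probability at least $0.99-\delta$. On the other hand, $\mathcal M(y\in K_+)=V$, so
$$
\hat P\left(y\in K_+,\ w<\frac1{100V}\right)\le0.01 .
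$$
Combining these bounds with (\ref{two}), and including the failure probabilities of the earlier steps, we find that with probability at least $0.9$,
$$
\frac{\Vol(K)}{200H}\le\frac1w\le100(1+\lambda)^n\,\Vol(K).
$$
The logarithm of the ratio between the output and the volume radius is therefore, in absolute value, at most
$$
\lambda+C_2\tau^2\log n+\frac6n\le C\sigma\log n\le\frac\eta2,
$$
provided that $c$ is small enough. Finally, $\tau^2n=1/(\tau\sigma^2)=n^{1/3}\sigma^{-4/3}$, so the time (\ref{time}) is at most $\exp(Cn^{1/3}\eta^{-4/3}\log^7n)$.
\qed

\end{document}
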